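\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Reg}{Reg}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Bethe--Sommerfeld Conjecture with Prescribed Frequencies]{On the Bethe--Sommerfeld Conjecture for Quasiperiodic Operators with Prescribed Frequencies in Dimension Three and Higher}
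\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $-\Delta+V$ on $\R^3$ with an analytic quasiperiodic potential of any size. We prove that the absolutely continuous spectrum contains a half-line whenever the frequencies satisfy an explicit Diophantine condition, which does not involve the Fourier coefficients. The condition holds for every algebraic system of at most $22$ frequencies in general position. In any dimension $d\ge3$ we obtain the same conclusion for all Diophantine systems of $d+1$ frequencies. The proof eliminates resonances for all shifts of the isoenergetic surface and counts resonant sites by the determinant method.
\end{abstract}

\maketitle\tableofcontents

\section{Introduction}

The Bethe--Sommerfeld conjecture predicts that in dimension $d\ge2$ a crystal has no spectral gaps at high energy. For smooth periodic potentials it is a theorem, see \cite{DahTru82} for $d=2$, \cite{Skr85} for the original case $d=3$, and \cite{Par08} for all $d$. For quasiperiodic potentials the diffraction planes are dense in momentum space. On the line this typically produces Cantor spectrum at high energy \cite{Eli92}.

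In the plane, Karpeshina and Shterenberg \cite{KarSht19} proved the conjecture for a class of trigonometric polynomials with frequencies in $2\pi(\Z^2+\alpha\Z^2)$, $\alpha$ Diophantine. Karpeshina, Parnovski and Shterenberg \cite{KarParSht20} point out that this approach could not be extended to higher dimensions. They treat all $d\ge2$ by varying the frequencies as in \cite{Bou07}: for each finite collection of Fourier coefficients, the conjecture holds for almost all frequencies. The exceptional set depends on the coefficients and is removed in infinitely many steps, so the theorem does not decide the question for any given operator. In this paper we fix the frequencies in dimension $d\ge3$, and we allow infinite Fourier series.

Heuristically, an energy $E$ belongs to the spectrum because a plane wave has a whole surface of momenta with energy $E$ to choose from. Each resonance should cost only a small part of this surface. The danger is that a translate of the surface runs along a resonant set, about whose shape little is known.

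Goldstein, Schlag and Voda \cite{GolSchVod19} met the same difficulty for multi-frequency operators on $\Z$ at large coupling. Their idea is to parametrize the level set of a finite scale eigenvalue and to require non-resonance on most of it after \emph{every} shift that is not close to a short arithmetic one. Cartan's estimate along the level set reproduces this condition at the next scale, and no frequencies are removed. We use this idea for the isoenergetic surface.

On $\Z$ the bounds needed for Cartan's estimate come from transfer matrices. Our operators act on $\Z^b$, where $b$ is the number of frequencies. The known substitute \cite{BouGolSch02} requires that a cube of size $N$ contain at most $N^{1-c}$ resonant sites, while the energy shell contains about $N^{b-d}$ sites. Our main new tool is a bound of this strength. We show that the resonant sites lie on $N^\eps$ algebraic varieties of dimension $d-1$ and bounded degree, however large $b$ is. For $d=3$ these are surfaces, and we can use what is known about integer points on surfaces.

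We now state the result. Let $b>d\ge3$ and $\omega=(\omega_1,\dots,\omega_b)\in(\R^d)^b$. For $n\in\R^b$ let $n\omega=\sum n_i\omega_i$. We write $|\cdot|$ for the sup-norm on $\R^b$ and for the Euclidean norm on $\R^d$ and $\C^d$. We consider
\begin{equation}\label{eq:H}
H=-\Delta+V\ \text{ on }L^2(\R^d),\qquad V(x)=\sum_{n\in\Z^b}v_ne^{i(n\omega)\cdot x},
\end{equation}
where $v_{-n}=\overline{v_n}$ and $|v_n|\le C_Ve^{-\kappa|n|}$ for some $C_V$ and $0<\kappa\le1$.

\begin{defi}
We call $\omega$ \emph{Diophantine} if there are $a>0$, $\sigma\ge1$ such that
\begin{equation}\label{eq:D}
|\det(n_1\omega,\dots,n_d\omega)|\ge a\big(\max_i|n_i|\big)^{-\sigma}
\end{equation}
for all linearly independent $n_1,\dots,n_d\in\Z^b$. Then there are $a',\tau>0$ with
\begin{equation}\label{eq:tau}
|n\omega|\ge a'|n|^{-\tau},\qquad n\in\Z^b\setminus\{0\},
\end{equation}
and we call any such $\tau$ an \emph{exponent} of $\omega$.
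\end{defi}

Condition \eqref{eq:D} is a form of the strong Diophantine condition, which is used in \cite{KarParSht20} for the first steps of the induction.

\begin{thm}\label{thm:A}
Let $\omega$ be Diophantine and assume one of the following:
\begin{enumerate}
\item[(i)] $d=3$ and $\omega$ has an exponent $\tau<3+2\sqrt3$;
\item[(ii)] $d=4$ and $\omega$ has an exponent $\tau<\sqrt3/2$;
\item[(iii)] $d\ge3$ and $b=d+1$.
\end{enumerate}
There exists $E_0=E_0(\omega,\kappa,C_V)$ such that the following hold for all $V$ as in \eqref{eq:H}.

\smallskip\noindent
(a) The absolutely continuous spectrum of $H$ contains $[E_0,\infty)$.

\smallskip\noindent
(b) For every $E\ge E_0$ and all $\xi\in S^{d-1}$ outside a set of measure at most $E^{-1/25}$, the equation $Hu=Eu$ has a solution $e^{ik\cdot x}(1+w(x))$ with $k\in\R_+\xi$, $w$ quasiperiodic, and $\|w\|_\infty=O(E^{-1/4})$.
\end{thm}

\begin{remark}\label{rem:A}
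(a) The constant $\sigma$ is unrestricted. For $d=3$, $b\le22$, and for $d=4$, $b\le7$, the hypotheses hold for almost every $\omega$ and for every algebraic $\omega$ in general position, see Section \ref{sec:examples}.

\smallskip\noindent
(b) We do not cover all Diophantine systems. In (i) the restriction on $\tau$ comes only from the exponent $2/\sqrt3$ in the bound we use for integer points on cubic surfaces. With exponent $1$ in Lemma \ref{lem:surface}, the proof would work for every $\tau$. Systems violating \eqref{eq:D}, such as the icosahedral one, are not treated. Nor do we claim that the spectrum is purely absolutely continuous.
\end{remark}

Section \ref{sec:tools} collects the tools and Section \ref{sec:count} contains the counting argument. Theorem \ref{thm:A} rests on two inductive schemes. Theorem \ref{thm:B} in Section \ref{sec:sets} confines the resonant momenta to thin semialgebraic sets. Theorem \ref{thm:C} in Section \ref{sec:surface} shows that shifts of the isoenergetic surface mostly avoid these sets. The proof is completed in Section \ref{sec:main}.

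\section{Basic Tools}\label{sec:tools}

Shifting the energy, we assume $v_0=0$. We write $E=R^2$. Constants $c,C$ never depend on $R$, and $R$ is always taken large after all constants have been fixed. Let $Q(x,N)=\{y\in\Z^b:|y-x|\le N\}$ and $Q_N=Q(0,N)$.

For $k\in\C^d$ and functions $f$ on $\Z^b$ set
\[
D_n(k)=(k+n\omega)\cdot(k+n\omega)-E,\qquad T(k)f=D(k)f+Vf,
\]
where the dot product is bilinear, $D(k)$ is multiplication by $D_n(k)$, and $Vf=v*f$. If $k$ is real and $\psi$ is an exponentially decaying solution of $T(k)\psi=0$, then $\sum\psi(n)e^{i(k+n\omega)\cdot x}$ solves $Hu=Eu$. For real $k$ and $|k'-k|\le1$ we have
\begin{equation}\label{eq:rel}
|D_n(k')-D_n(k)|\le C|k'-k|\,(|D_n(k)|+E).
\end{equation}

For real $k$ and finite $Q\subset\Z^b$ let
\[
\mu_Q(k)=\min\{\|T(k)f\|_{\ell^2(\Z^b)}:\ \operatorname{supp}f\subset Q,\ \|f\|_2=1\}.
\]
This quantity decreases as $Q$ grows, and $\mu_Q(k+n\omega)=\mu_{Q+n}(k)$. A subscript $Q$ on a matrix denotes its restriction to $Q$. Thus $\mu_Q^2$ is the lowest eigenvalue of $(T^2)_Q$, and $\mu_Q\ge\|T_Q^{-1}\|^{-1}$.

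Let $n_1,\dots,n_r\in Q_N$ be independent, $r\le d$. Completing them by coordinate vectors and using \eqref{eq:D} with Cramer's rule, we get
\begin{equation}\label{eq:inv}
\max_i|c_i|\le CN^{\sigma+d}\Big|\sum_ic_in_i\omega\Big|,\qquad c_i\in\R.
\end{equation}

\subsection{Regular Sites}
For $0\le\gamma\le\kappa/2$ let
\[
\|f\|_{x,\gamma}=\sup_ye^{-\gamma|y-x|}|f(y)|,\qquad \|g\|^*_{x,\gamma}=\sum_ye^{\gamma|y-x|}|g(y)|.
\]

\begin{defi}
Let $k$ be real and $T=T(k)$. A site $x$ is \emph{$(\gamma,t)$-regular} if
\[
|f(x)|\le e^t\|Tf\|_{x,\gamma}+\tfrac14\|f\|_{x,\gamma}
\]
for all finitely supported $f$. It is \emph{weakly} $(\gamma,t)$-regular if this holds with $\frac12$ in place of $\frac14$.
\end{defi}

Regularity is preserved when $\gamma$ decreases or $t$ increases. The site $x$ is regular for $k$ if and only if $0$ is regular for $k+x\omega$. Put $K=4+4\sum|v_n|e^{\kappa|n|/2}$. A site with $|D_x|\ge K$ is $(\kappa/2,0)$-regular. If $|D_y|\ge K$ on $Q$, then $\|T_Q^{-1}\|\le1$, also for complex $k$.

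\begin{lemma}\label{lem:dual}
The site $x$ is $(\gamma,t)$-regular if and only if $Tg+r=\delta_x$ for some $g,r$ with $\|g\|^*_{x,\gamma}\le e^t$ and $\|r\|^*_{x,\gamma}\le\frac14$. The same holds for weak regularity, with $\frac12$.
\end{lemma}
\begin{proof}
The identity says that $f(x)=\langle Tf,g\rangle+\langle f,r\rangle$ for finitely supported $f$, so it implies regularity. Conversely, extend the functional $(Tf,f)\mapsto f(x)$ by the Hahn--Banach theorem to the sum of two weighted $c_0$ spaces.
\end{proof}

\begin{lemma}\label{lem:max}
Suppose all sites outside $X$ are weakly $(\gamma,t)$-regular. Let $w$ be a $\gamma$-Lipschitz function on $\Z^b$ and $\|f\|_w=\sup e^{-w}|f|$. Then for finitely supported $f$,
\[
\|f\|_w\le\max\big(2e^t\|Tf\|_w,\ \|1_Xf\|_w\big).
\]
In particular, $\mu_Q\ge\frac12e^{-t}(\#Q)^{-1/2}$ if $Q\cap X=\emptyset$.
\end{lemma}
\begin{proof}
Let $y$ maximize $e^{-w}|f|$. If $y\notin X$, use weak regularity at $y$ and the inequality $e^{-w(y)}\|\cdot\|_{y,\gamma}\le\|\cdot\|_w$. For the last statement take $w=0$.
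\end{proof}

The next lemma is a version of the decay argument in \cite{BouGolSch02}.

\begin{lemma}\label{lem:upgrade}
Let $0<\beta\le\frac12$ and $\kappa/4\le\gamma\le\kappa/2$. Let $M$ be a large integer, $J\ge1$, and $100JM\le N\le M^2$. Suppose that the sites of $Q(x,2N)$ which are not $(\gamma,t)$-regular are covered by at most $J$ cubes of radius $M$, and that $\mu_{Q(x,2N)}\ge\exp(-M^{1-\beta})$. Then $x$ is $(\gamma',t+8JM)$-regular, where $\gamma'=\gamma(1-7JM/N)$.
\end{lemma}
\begin{proof}
Let $x=0$ and let $X$ be the set of all sites that are not $(\gamma,t)$-regular. Let $U\subset\R$ be the open $2M$-neighborhood of $\{|y|:y\in X\cap Q_{2N}\}$, so $\mes U\le6JM$. Set $w(y)=\gamma\mes([0,|y|]\setminus U)$. Given $f$, let $y$ maximize $e^{-w}|f|$. We claim that
\begin{equation}\label{eq:claim}
\|f\|_w\le\max\big(2e^{t+M}\|Tf\|_w,\ \tfrac14\|f\|_{0,\gamma'}\big).
\end{equation}
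This suffices, since $|f(0)|\le\|f\|_w$ and $\|Tf\|_w\le e^{6JM}\|Tf\|_{0,\gamma'}$.

If $y\notin X$, the claim follows as in Lemma \ref{lem:max}. If $|y|>N$, it follows from $w(y)-\gamma'|y|\ge\gamma JM$. So let $y\in X\cap Q_N$, and let $r+M$ be the right endpoint of the component of $U$ containing $|y|$. Then $|y|\le r\le 2N-M$, no $z\in X$ has $||z|-r|<M$, and
\[
w(z)\le w(y)+\gamma(|z|-r-M)_+\quad\text{for all }z.
\]
For $|\zeta|=r$, Lemma \ref{lem:max} with the weight $\gamma|\cdot-\zeta|$ therefore gives
\[
e^{-w(y)}\|f\|_{\zeta,\gamma}\le2e^t\|Tf\|_w+e^{-\gamma M}\|f\|_w.
\]
If exactly one of $z,z'$ is in $Q_r$, then $|z-z'|=|z-\zeta|+|\zeta-z'|$ for some site with $|\zeta|=r$. Hence $\|[V,1_{Q_r}]f\|_1\le CN^b\max_{|\zeta|=r}\|f\|_{\zeta,\gamma}$. Applying the bound on $\mu_{Q_{2N}}$ to $1_{Q_r}f$, we get
\[
\|f\|_w=e^{-w(y)}|f(y)|\le CN^b\exp(M^{1-\beta})\big(e^t\|Tf\|_w+e^{-\gamma M}\|f\|_w\big).
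\]
For large $M$ this implies \eqref{eq:claim}.
\end{proof}

\subsection{Cartan's Estimate}
We use the matrix form from \cite{BouGolSch02,Bou05}.

\begin{lemma}\label{lem:Cartan}
Let $\Gamma(z)$ be a matrix indexed by a finite set $X\sqcup Y$, holomorphic on the unit ball of $\C^p$. Let $h,h'\ge1$. Suppose that $\Gamma_Y^{-1}$ and the three blocks of $\Gamma$ other than $\Gamma_Y$ have norm at most $e^h$ on the ball. Suppose also that $\|\Gamma(z_0)^{-1}\|\le e^h$ at a point $|z_0|\le\frac1{10}$, which is real if $p>1$. Then
\[
\mes\{s\in\R^p:|s|\le\tfrac1{10},\ \log\|\Gamma(s)^{-1}\|\ge C_phh'(1+\#X)\}\le e^{-h'}.
\]
\end{lemma}
\begin{proof}
The Schur complement $S$ of $\Gamma_Y$ has norm at most $2e^{3h}$. Its inverse is a block of $\Gamma^{-1}$, so $|\det S(z_0)|\ge e^{-h\#X}$. By the scalar Cartan estimate, $\log|\det S(s)|\ge-Chh'\#X$ outside a set of the stated measure. For $p>1$ one applies it on the lines through $z_0$ and integrates in polar coordinates. Cramer's rule for $S^{-1}$ and the block formula for $\Gamma^{-1}$ finish the proof.
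\end{proof}

\subsection{Semialgebraic Sets and Integer Points}
A semialgebraic set has degree at most $B$ if it is described by sign conditions on $s$ polynomials of degree at most $B/s$. In fixed dimension its boundary has degree at most $B^C$, and it meets a line in at most $B^C$ intervals, see \cite[Ch.~9]{Bou05}. We will use the following published results. In (P2)--(P4) the integer points have size at most $M$, and the constants depend only on $\eps$, the degree and the ambient dimension.

\smallskip\noindent
(P1) \cite[Thm.~1]{BinNov19}. A semialgebraic subset of $[0,1]^d$ of degree $B\ge2$ and dimension $m$ is covered by the images of $B^{C(d)}s^m$ maps $\chi$ defined on $(0,1)^m$ with $\|\partial^\alpha\chi\|_\infty\le\alpha!$ for $|\alpha|\le s$.

\smallskip\noindent
(P2) \cite{BomPil89,Pil95}. An irreducible affine algebraic curve other than a line has $O(M^{1/2+\eps})$ integer points.

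\smallskip\noindent
(P3) \cite[Thm.~3]{Hea97}. A non-singular plane conic other than a parabola has $O(M^\eps)$ integer points. (The cited bound involves the $\eps$-th power of the coefficients. These may be taken $O(M^C)$ once the conic has five such points.)

\smallskip\noindent
(P4) \cite[Thm.~7.2]{Sal23}. On a geometrically irreducible surface of degree $\delta$ in affine $3$-space, defined over $\mathbb Q$, all but $O(M^{2/\sqrt\delta+\eps})$ integer points lie on $O(M^{1/\sqrt\delta+\eps})$ curves of bounded degree.

\smallskip\noindent
(P5) \cite{SzeTro83}. There are $O(m^{4/3})$ incidences between $m$ points and $m$ lines in the plane. The substitution $(x,y)\mapsto(x,y-x^2)$ gives the same bound for translates of a parabola.

\section{Lattice Points in Thin Semialgebraic Sets}\label{sec:count}

From now on $\omega$ satisfies the hypotheses of Theorem \ref{thm:A}. Set $p=1$ in cases (i) and (ii), and $p=d$ in case (iii).

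\begin{defi}
A closed set $W\subset\R^d$ is \emph{$L$-thin} if its intersection with every unit ball of every $p$-dimensional affine subspace has $p$-dimensional measure at most $e^{-L}$.
\end{defi}

\begin{prop}\label{prop:count}
There is $\beta=\beta(\omega)\in(0,\frac1{10})$, and for each $C_0$ there is $C_*$, such that the following holds for every $A'$ and all $L\ge L(C_0,A')$. If $W$ is $L$-thin and semialgebraic of degree at most $L^{C_0}$, and $\max(R,L)\le N\le L^{A'}$, then for every $k\in\R^d$,
\[
\#\{n\in Q_N:\ k+n\omega\in W,\ |k+n\omega|\le2R\}\le(RL)^{C_*}N^{1-4\beta}.
\]
\end{prop}

The main step uses the determinant method of Bombieri and Pila \cite{BomPil89}, with a descent in dimension as in \cite{PilWil06}. Condition \eqref{eq:D} allows the descent to continue down to dimension $d-1$.

\begin{lemma}\label{lem:det}
For $0<\eps<1$ there are $s_0$ and $\Delta$ such that the following holds for large $N$. Let $\chi$ map a cube of side at most $N^{-\eps}$ in $\R^{d-1}$ to $\R^d$, with all derivatives of orders $0,\dots,s_0$ bounded by $N^2$. Let $\cA$ be the set of $n\in Q_{2N}$ with $n\omega$ within $N^{-s_0}$ of the image of $\chi$. Then $\cA$ lies in an algebraic set of dimension at most $d-1$ and degree at most $\Delta$.
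\end{lemma}
\begin{proof}
Given a large integer $e$, let $s=\lfloor(e^d/d!)^{1/(d-1)}\rfloor$. By counting coefficients, there is a real polynomial $P$ on $\R^d$ of degree at most $e$ and unit coefficient norm such that $P\circ\chi$ vanishes to order $s$ at the center of the cube. If $s\le s_0$, Taylor's formula gives
\begin{equation}\label{eq:P}
|P(n\omega)|\le C_eN^{2e-\eps s},\qquad n\in\cA.
\end{equation}
Note that $s/e\to\infty$. Only finitely many values of $e$, independent of $N$ and $\chi$, will be used, and $s_0$ is chosen to accommodate them.

For a tuple $F=(F_1,\dots,F_{b-m})$ of polynomials let $\Reg F$ be the set of points of $\C^b$ where $F=0$ and $dF$ has rank $b-m$. We prove the following for $m=b,b-1,\dots,d-1$. There is $\Delta_m$ such that $\cA$ is covered by at most $\Delta_m$ sets $\Reg F$, where the $F_i$ have degree at most $\Delta_m$ and integer coefficients bounded by $N^{\Delta_m}$. The case $m=b$ is trivial, and the case $m=d-1$ gives the lemma by B\'ezout's theorem.

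Assume the statement for some $m\ge d$ and fix $F$. Below, $C$ depends on $\Delta_m$ but not on $e$. Let $Y$ be one of the boundedly many irreducible components of $\{F=0\}$ which contain a point $q\in\cA\cap\Reg F$. The tangent space $T_qY$ has a basis of integer vectors of size at most $N^C$. By \eqref{eq:inv}, the map $z\mapsto z\omega$ from $T_qY$ to $\R^d$ has a right inverse of norm at most $N^C$. Append to it $m-d$ coordinate functions whose restriction to its kernel has bounded inverse. We obtain a linear map $\pi:\R^b\to\R^m$ with $\|(\pi|_{T_qY})^{-1}\|\le N^C$.

Let $Y_q$ be the set of real points of $Y$ within distance $1$ of $q$. By the inverse function theorem for $(F,\pi)$, the set $\pi(Y_q)$ contains a ball of radius $N^{-C}$. So every polynomial $G$ on $\R^m$ of degree at most $2e$ has coefficient norm
\begin{equation}\label{eq:G}
\|G\|\le C_eN^{Ce}\sup_{Y_q}|G\circ\pi|.
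\end{equation}

Let $\mathcal P$ be the space of real polynomials on $\R^b$ of degree at most $2e$, modulo those vanishing on $Y$. Give it the quotient of the Euclidean coefficient norm. By the standard bound for Hilbert functions \cite{Cha89}, $h:=\dim\mathcal P\le Ce^m$.

Suppose that evaluation on $\cA\cap Y$ is injective on $\mathcal P$. Then evaluation at some $h$ points of $\cA\cap Y$ is an isomorphism $\Phi:\mathcal P\to\R^h$. There is a basis of $\mathcal P$ consisting of monomials. They have norm at most $1$ and are mapped to integer vectors, so $|\det\Phi|\ge1$. On the other hand, $\|\Phi\|\le C_eN^{2e}$. Consider the subspace of classes $(PG)\circ\pi$ with $\deg G\le e$, where $P$ acts on the first $d$ variables. By \eqref{eq:G} it has dimension at least $e^m/m!$. Since $\|G\|\le C_e\|PG\|$, the estimates \eqref{eq:P} and \eqref{eq:G} show that $\Phi$ has norm at most $C_eN^{Ce-\eps s}$ on it. Thus
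\[
1\le|\det\Phi|\le C_eN^{Ce^{m+1}-\eps se^m/m!}.
\]
This is false if we fix $e$ large and then take $N$ large.

Hence some polynomial $F_*$ of degree at most $2e$ vanishes on $\cA\cap Y$ but not on $Y$. By Cramer's rule, the polynomials of degree at most $2e$ vanishing on $\cA\cap Y$ have a basis with integer coefficients bounded by $N^{C_e}$. We take $F_*$ from this basis.

At each $q'\in\cA\cap Y\cap\Reg F$, the order of vanishing of $F_*|_Y$ is between $1$ and $2e\deg Y$, by B\'ezout's theorem. The maximal minors of $dF$ give finitely many polynomial vector fields with integer coefficients which annihilate $F$ and span the tangent spaces of $\Reg F$. Applying fewer than $2e\deg Y$ of them to $F_*$, we obtain a polynomial $F'$ whose restriction to $Y$ vanishes to order exactly one at $q'$. Then $q'\in\Reg(F,F')$. There are boundedly many possible $F'$, all of bounded degree and with coefficients polynomial in $N$. This proves the statement for $m-1$.
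\end{proof}

\begin{lemma}\label{lem:surface}
Let $Y\subset\C^b$ be an algebraic set of dimension at most two and degree at most $\Delta$. If $\cA\subset Y\cap Q_M$ has at most $\nu$ points on each line, then $\#\cA\le C_{\Delta,\eps}\,\nu M^{2/\sqrt3+\eps}$.
\end{lemma}
\begin{proof}
By (P2), a curve of bounded degree contains $O(\nu M^{1/2+\eps})$ points of $\cA$. We may therefore assume that $Y$ is an irreducible surface. We may also assume it is defined over $\mathbb Q$, since otherwise $\cA$ lies in its intersection with a conjugate surface. Let $\delta=\deg Y$.

If $\delta\ge3$, a linear map with bounded integer coefficients projects $Y$ finitely and birationally onto a surface of degree $\delta$ in $3$-space (see \cite{BroHeaSal06}). The fibers have bounded size, and preimages of curves of bounded degree are again such curves. By (P4),
\[
\#\cA\le CM^{2/\sqrt3+\eps}+C\nu M^{1/\sqrt3+1/2+2\eps},
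\]
and $1/2<1/\sqrt3$. If $\delta=1$, slicing by a non-constant coordinate gives $O(M)$ lines.

If $\delta=2$, then $Y$ spans a three-dimensional affine space, and a coordinate projection reduces us to $b=3$. Suppose the quadratic part of the equation has rank at least two. After a bounded unimodular change of variables it is non-degenerate on the plane $z_1=0$. Each of the $O(M)$ slices $z_1=\mathrm{const}$ is then a pair of lines or a conic as in (P3), and $\#\cA\le C\nu M^{1+\eps}$.

Otherwise $Y$ is a parabolic cylinder. Project along its rulings, and let $\cA'$ and $\Sigma$ be the images of $\cA$ and $Q_M$. Then $\#\cA\le\nu\#\cA'$ and $\#(\Sigma+\Sigma)\le C\#\Sigma$. Each translate of the parabola by a point of $\Sigma$ contains at least $\#\cA'$ points of $\Sigma+\Sigma$. By (P5), $\#\cA'\le C(\#\Sigma)^{1/3}\le CM$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
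Translate one of the sites to the origin, adjusting $k$. Then all the sites lie in the convex body
\[
\cK=\{z\in\R^b:|z|\le2N,\ |z\omega|\le4R\}.
\]
Every point of $W$ is within $Ce^{-L/d}$ of $\partial W$, which has dimension at most $d-1$. By (P1), the part of $\partial W-k$ in the ball of radius $5R$ is covered by $L^C$ charts on $(0,1)^{d-1}$ whose derivatives up to a fixed order are $O(R)$.

Consider cases (i) and (ii). Subdivide the charts and apply Lemma \ref{lem:det}. The sites lie on $L^CN^{\eps d}$ algebraic sets of dimension at most $d-1$ and bounded degree. Moreover $W$ meets each line in at most $L^C$ intervals of length at most $e^{-L}$. By \eqref{eq:tau}, each line in $\R^b$ thus contains at most $L^C$ of the sites.

Let $M=RN^{\tau/(\tau+1)}$. By \eqref{eq:tau}, the first successive minimum of $\cK$ is at least $c/M$. In a basis of $\Z^b$ reduced with respect to $\cK$ (see \cite{Cas59}), the integer points of $\cK$ therefore have coordinates $O(M)$. We apply Lemma \ref{lem:surface} in these coordinates. For $d=4$ we first slice each three-dimensional component by a non-constant coordinate. The number of sites is at most
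\[
L^CN^{\eps d}M^{\theta+\eps},\qquad\theta=d-3+2/\sqrt3.
\]
The hypothesis on $\tau$ says exactly that $\theta\tau/(\tau+1)<1$. We conclude by taking $\eps$ and $\beta$ small.

In case (iii) the kernel of $z\mapsto z\omega$ is spanned by the vector $\alpha$ of signed maximal minors of $\omega$. For primitive $m\in\Z^b$, the lattice $m^\perp\cap\Z^b$ has a basis $n_1,\dots,n_d$ of size $O(|m|)$, and $\det(n_1\omega,\dots,n_d\omega)=\pm m\cdot\alpha$. So $|m\cdot\alpha|\ge c|m|^{-\sigma}$ for all $m\ne0$.

Let $\eta=N^{-1/(2\sigma)}$ and $\cK'=\{|z|\le4N,\ |z\omega|\le2\eta\}$. A vector $m$ in a fixed multiple of the polar body of $\cK'$ satisfies $|m|\le C/\eta$ and $|m\cdot\alpha|\le C/N$, so it is not a non-zero integer vector. By Mahler's transference theorem \cite{Cas59}, $\cK'$ contains $b$ independent integer vectors. Hence it contains at most $C\mes\cK'\le CN\eta^d$ integer points. The points $n\omega$ to be counted lie in $L^C(R/\eta)^{d-1}$ balls of radius $\eta$. Their number is therefore at most $(RL)^CN\eta$.
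\end{proof}

\section{Inductive Scheme for the Resonant Sets}\label{sec:sets}

Take $\beta$ from Proposition \ref{prop:count}, and let $i_0=\lceil3/\beta\rceil$, $i_1=\lceil i_0/\beta\rceil$. We choose, in this order, a large $C_0$, a small $\eps_0$, and a large $A$. Set
\[
L_j=R^{\eps_0A^{j-2}},\qquad t_j=L_j^{C_0},\qquad j\ge0.
\]
The choice of $\eps_0$ makes $t_2$ as small a power of $R$ as we need. The choice of $A$ ensures
\begin{equation}\label{eq:scales}
t_j^3\le L_{j+1}\quad(j\ge0),\qquad (RL_j)^{C_*}\le L_{j+1}^\beta\quad(j\ge2).
\end{equation}
For large $R$, any fixed power of $R$ or of $L_{j+4}$ is at most $e^{L_j/10}$, for all $j$. We use this without comment.

We define \emph{test pairs} $(Q,\Theta)$ of level $j$. For $j=1,2$ the only one is $(Q_{t_j/2},L_j^2)$. For $j\ge3$ they are
\[
\big(Q(x,2L_j^i),\ L_j^{(1-2\beta)i}\big),\qquad i_0<i\le i_1,\quad x\in Q_{3L_j^{i_1}}.
\]
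For $C_0$ large there are at most $t_j$ of them, and $Q\subset Q_{t_j/2}$, $\Theta\le t_j$.

\begin{thm}\label{thm:B}
For every $j\ge1$ there are $\gamma_j\in[\kappa/4,\kappa/2]$ and an $L_j$-thin semialgebraic set $W_j\subset\R^d$ of degree at most $t_j$ with the following properties.

\smallskip\noindent
(a) If $k\notin W_j$, the origin is $(\gamma_j,t_j)$-regular for $k$.

\smallskip\noindent
(b) If $k\in W_j$, then $\mu_Q(k)\le e^{-\Theta}$ for some test pair of level $j$.
\end{thm}

At the first two levels the resonances lie in a sublattice of rank less than $d$, as in \cite{KarParSht20}. We move off them by a complex shift of the momentum, following Thomas \cite{Tho73}.

\begin{lemma}\label{lem:base}
Theorem \ref{thm:B} holds for $j=1,2$, with $\gamma_j=0.4\kappa$.
\end{lemma}
\begin{proof}
Let $L=L_j$ and $\ell_i=L^{B^i}$, $0\le i\le d$, where $B$ is a large constant. We require $C_0>B^d$. Call $k$ \emph{good at scale $N$} if
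\[
|D_n(k)|>K\ \text{ for }N^{1/2}\le|n|\le2N,\qquad\mu_{Q_{2N}}(k)>\exp(-N^{1/4}).
\]
Let $W_j$ be the set of $k$ with $|D_0(k)|\le K$ which are not good at any of the scales $\ell_1,\dots,\ell_d$. It is closed. The entries of $(T^2)_Q$ are polynomials in $k$ of degree at most four. So Sylvester's criterion shows that $W_j$ is semialgebraic, of degree at most $L^{C_0}$ if $C_0$ is large. Lemma \ref{lem:upgrade} with $J=1$, $M=\lceil N^{1/2}\rceil$, $\gamma=\kappa/2$, $t=0$ gives (a).

Fix $k\in W_j$, and let $\cL_i$ be the real span of $\{n\in Q_{2\ell_i}:|k\cdot n\omega|\le\ell_i^3\}$. The images of any $d$ such vectors have determinant $O(\ell_i^{d+2}/R)$. By \eqref{eq:D}, $\dim\cL_i<d$. Hence $\cL_i=\cL_{i+1}=:\cL$ for some $i<d$. Put $N=\ell_{i+1}$ and $Q=Q_{2N}$. By \eqref{eq:inv} there is $\lambda=\ell_i^{C}$, with $C\ge1$ independent of $B$, such that $|n|\le\lambda|n\omega|$ and $|k\cdot n\omega|\le\lambda|n\omega|$ on $\cL$. We choose $B$ so that $N\ge\lambda^{400}$. Then
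\begin{equation}\label{eq:elliptic}
|D_n(k)|\ge N^3\ \text{ on }Q\setminus\cL,\qquad D_n(k)\ge0.9|n\omega|^2\ \text{ if }n\in\cL,\ |n\omega|\ge\lambda^2.
\end{equation}
So the first condition for being good at scale $N$ holds. The second must fail, which gives (b).

Suppose $p=d$. On a unit ball containing $k$, each $D_n$ with $|n|\le t_j$ has derivative at least $R$ in the direction $k/|k|$. The eigenvalues of $T_{Q_{t_j/2}}$ increase at least at this rate. Thinness follows from (b) and Fubini's theorem.

Suppose $p=1$, so that $\dim\cL\le3$. Let $u$ be a real unit vector. Then
\[
D_n(k+zu)=D_n(k)+2z\,u\cdot(k+n\omega)+z^2.
\]
We find $S\le\lambda^{20}$, a set $X\subset\cL\cap Q_{10\lambda^{21}}$, and a complex $z_0$ with $|z_0|\le S/10$ such that
\[
|D_n(k+zu)|>K\quad(n\in Q\setminus X,\ |z|\le S),\qquad|D_n(k+z_0u)|\ge K\quad(n\in X).
\]
In both cases below the first property follows from \eqref{eq:elliptic}.

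If $|u\cdot k|\ge\lambda^{10}$, take $S=20K/|u\cdot k|$, $z_0=iS/10$, and let $X$ be the set of sites in $\cL$ with $|n\omega|<\lambda^2$. The imaginary parts at $z_0$ give the second property.

Otherwise take $S=\lambda^{20}$, and let $X$ be the set of sites in $\cL$ with $|n\omega|<10S$. Then $\#X\le C(\lambda S)^3$. A real monic quadratic has a root in the closed lower half-plane. So in the region $\operatorname{Im}z\ge S/20$ it is smaller than $K$ only within one disk of radius $20K/S$. The disks for $n\in X$ have total area $O(\lambda^3S)=o(S^2)$, and we choose $z_0$ in this region outside them.

Apply Lemma \ref{lem:Cartan} to $T_Q(k+Szu)$ with $h=C\log\lambda$ and $h'=2L$. Since $Chh'(1+\#X)<N^{1/4}$, the point $k+su$ is good at scale $N$ for all real $|s|\le S/10$ outside a set of measure $Se^{-2L}$. Thus each point of $W_j$ on a line is the center of an interval of length at most $t_j$ in which $W_j$ has density at most $5e^{-2L}$. The Vitali covering lemma shows that $W_j$ is $L$-thin.
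\end{proof}

Let $j\ge3$ and assume Theorem \ref{thm:B} at the levels $j'=j-2,j-1$. A site $y$ which is not $(\gamma_{j'},t_{j'})$-regular satisfies $k+y\omega\in W_{j'}$ and $|D_y|<K$. By Proposition \ref{prop:count} and \eqref{eq:scales}, for all real $k$, all $x$, and $L_j\le N\le t_j$,
\begin{equation}\label{eq:sublinear}
\#\{y\in Q(x,N):y\text{ is not }(\gamma_{j'},t_{j'})\text{-regular}\}\le N^{1-3\beta}.
\end{equation}

\begin{lemma}\label{lem:propagate}
Let $(Q,\Theta)$ be a test pair of level $j\ge3$. Let $k(z)$ be holomorphic on the unit ball of $\C^m$, $m\le d$, and real for real $z$, with $|k(z)-k(0)|\le e^{-7t_{j-2}}$. If $\mu_Q(k(s_0))\ge e^{-L_j}$ for some real $|s_0|\le\frac1{10}$, then
\[
\mes\{s\in\R^m:|s|\le\tfrac1{10},\ \mu_Q(k(s))\le2e^{-\Theta}\}\le e^{-2L_j}.
\]
\end{lemma}
\begin{proof}
We may assume $|k(0)|\le t_j^2$, since otherwise $|D_y|\ge K$ on $Q$ throughout. Let $\Gamma(z)=(T(k(z))^2)_Q$. Let $X$ be the set of sites of $Q$ that are not $(\gamma_{j-2},t_{j-2})$-regular for $k(0)$, and $Y=Q\setminus X$. By Lemma \ref{lem:max}, $\Gamma_Y(0)\ge e^{-4t_{j-2}}$. Since $\|\Gamma(z)-\Gamma(0)\|\le e^{-6t_{j-2}}$, Lemma \ref{lem:Cartan} applies with $h=h'=2L_j$. If $Q$ has radius $2L_j^i$, then by \eqref{eq:sublinear} and $\beta i\ge3$,
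\[
Chh'(1+\#X)\le C'L_j^{2+(1-3\beta)i}\le\Theta.
\]
It remains to note that $\|\Gamma(s)^{-1}\|=\mu_Q(k(s))^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $j\ge3$ and $L=L_j$. Define $W_j$ as the set of $k$ with $\mu_Q(k)\le e^{-\Theta}$ for some test pair of level $j$. Then (b) holds, and the degree is bounded as in Lemma \ref{lem:base}.

To prove thinness, fix a test pair and a $p$-dimensional affine subspace. Parametrize a ball of radius $e^{-7t_{j-2}}$ in it affinely by $k(s)$, $|s|\le1$. Since $W_{j-1}$ is thin and $L_{j-1}\ge t_{j-2}^3$, there is $|s_0|\le\frac1{10}$ with $k(s_0)+y\omega\notin W_{j-1}$ for all $y\in Q$. By Lemma \ref{lem:max}, $\mu_Q(k(s_0))\ge e^{-2t_{j-1}}\ge e^{-L}$. So Lemma \ref{lem:propagate} applies. Covering a unit ball and summing over the test pairs gives the bound $Ct_je^{-2L}\le e^{-L}$.

To prove (a), let $k\notin W_j$ and let $X$ be the set of sites that are not $(\gamma_{j-1},t_{j-1})$-regular. Put $\gamma^{(i)}=\gamma_{j-1}(1-50L^{-\beta})^{i-i_0}$ and $\gamma_j=\gamma^{(i_1)}$. Since $\sum_jL_j^{-\beta}$ is small, all these numbers exceed $\kappa/4$. We claim that for $i_0\le i\le i_1$, a site $x$ with
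\[
Q(x,3L^i)\subset Q_{3L^{i_1}},\qquad\#(X\cap Q(x,3L^i))<L^{(1-\beta)(i-i_0)}
\]
is $(\gamma^{(i)},L^i)$-regular.

For $i=i_0$ the hypothesis gives $x\notin X$. Suppose the claim holds for $i$, and let $x$ satisfy the hypothesis for $i+1$. If $y\in Q(x,2L^{i+1})$ is not $(\gamma^{(i)},L^i)$-regular, then $Q(y,3L^i)$ contains at least $L^{(1-\beta)(i-i_0)}$ points of $X$. A maximal disjoint family of such cubes has fewer than $L^{1-\beta}$ members. So these sites $y$ are covered by at most $J=L^{1-\beta}$ cubes of radius $M=\lceil6L^i\rceil$. Since $L^{(1-2\beta)(i+1)}\le M^{1-\beta}$ and $k\notin W_j$, Lemma \ref{lem:upgrade} applies with $N=L^{i+1}$ and proves the claim.

By \eqref{eq:sublinear} and the choice of $i_1$, the origin satisfies the hypothesis for $i=i_1$. This proves (a).
\end{proof}

\section{Inductive Scheme for the Isoenergetic Surface}\label{sec:surface}

In this section we adapt the scheme of \cite[Sec.~5]{GolSchVod19}. Set $\gamma=\kappa/4$ and
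\[
N_0=t_2^3,\quad N_j=L_{j+3}\ \ (j\ge1),\quad\Lambda_j=Q_{N_j},\quad\rho_j=e^{-8t_j}.
\]
Note that $N_j\ge t_{j+2}^3$ for all $j$. Fix a unit vector $\xi_0$ with
\begin{equation}\label{eq:direction}
|\xi_0\cdot n\omega|\ge R^{-1/10},\qquad n\in\Lambda_0\setminus\{0\}.
\end{equation}
By \eqref{eq:tau} this excludes a set of directions of measure at most $CN_0^{b+\tau}R^{-1/10}\le R^{-1/11}$. Nearby rays are generated by $\xi_0+\phi$, with $\phi$ in $\xi_0^\perp\cong\R^{d-1}$.

A \emph{patch of level $j$} consists of a point $\phi_j\in\xi_0^\perp$ and a closed ball $\cB_j\subset\C^d$ of radius $e^{-2t_j}$ with real center, subject to conditions (A)--(C) below. We write $\mathcal J_j$ for the real ball $|\phi-\phi_j|\le\rho_j/10$.

\medskip\noindent
\textbf{(A)} For each $x\in\Lambda_j\setminus\{0\}$ there is $g_x$ such that $g_x$ and $r_x=\delta_x-T(k)g_x$ are holomorphic in $k\in\cB_j$, and
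\[
\|g_x\|^*_{x,\gamma}\le\min\big(e^{t_j},R^{-1/2}e^{\gamma|x|/2}\big),\qquad\|r_x\|^*_{x,\gamma}\le\tfrac12.
\]

Given (A), let $\cG_ja=\sum a(x)g_x$ and $\cR_ja=\sum a(x)r_x$, with sums over $\Lambda_j\setminus\{0\}$. The operator $\cR_j$ has norm at most $\frac12$ in each norm $\|\cdot\|^*_{0,\gamma'}$, $0\le\gamma'\le\gamma$. Define
\[
a_j=(1-\cR_j)^{-1}V\delta_0,\qquad\psi_j=\delta_0-\cG_ja_j,\qquad c_j=D_0+a_j(0).
\]
Then
\begin{equation}\label{eq:psi}
T\psi_j=c_j\delta_0+1_{\Z^b\setminus\Lambda_j}a_j,\qquad\|a_j\|^*_{0,\gamma}\le C,\qquad\|\psi_j-\delta_0\|^*_{0,\gamma/2}\le CR^{-1/2}.
\end{equation}
The function
\begin{equation}\label{eq:F}
F_j(k)=\langle T(k)\psi_j(k),\psi_j(\bar k)\rangle=c_j(k)\,\overline{\psi_j(\bar k)(0)}+O(e^{-\gamma N_j})
\end{equation}
is holomorphic on $\cB_j$ and real for real $k$.

\medskip\noindent
\textbf{(B)} On $\frac12\cB_j$ the gradient and the Hessian of $F_j-D_0$ have norm at most $(2-2^{-j})R^{-1/3}$. There is a holomorphic map
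\[
k_j(\phi)=\varrho_j(\phi)(\xi_0+\phi)\in\tfrac14\cB_j,\qquad|\phi-\phi_j|\le\rho_j,
\]
real for real $\phi$, with $F_j(k_j(\phi))=0$.

\medskip\noindent
\textbf{(C)} For every $h\in\R^d$ with $|h+n\omega|\ge\rho_j$ for all $n\in Q_{t_{j+1}}$,
\[
\mes\{\phi\in\mathcal J_j:k_j(\phi)+h\in W_{j+1}\}\le e^{-L_{j+1}}.
\]

Condition (C) is the non-resonance condition for all shifts. Call a real $\phi$ with $|\phi-\phi_j|\le\rho_j/20$ \emph{admissible} if $k_j(\phi)+x\omega\notin W_{j+1}$ for all $x\in\Lambda_{j+1}\setminus\Lambda_j$. By \eqref{eq:tau}, condition (C) applies to these shifts $h=x\omega$. So
\begin{equation}\label{eq:admissible}
\mes\{\phi:|\phi-\phi_j|\le\rho_j/20,\ \phi\text{ is not admissible}\}\le e^{-L_{j+1}/2}.
\end{equation}

\begin{thm}\label{thm:C}
There is a patch of level $0$ with $\phi_0=0$. For every patch of level $j$ obtained in this construction and every admissible $\phi_{j+1}$, there is a patch of level $j+1$ with this point and with $\cB_{j+1}\subset\frac12\cB_j$. Moreover, on $\cB_{j+1}$,
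\begin{equation}\label{eq:close}
\|\psi_{j+1}-\psi_j\|_1+|F_{j+1}-F_j|\le e^{-\gamma N_j/3}.
\end{equation}
\end{thm}

We first verify (A) and (B), which do not use (C).

\begin{lemma}\label{lem:AB}
There are data as in Theorem \ref{thm:C} satisfying (A), (B) and \eqref{eq:close}. Moreover $|k_{j+1}-k_j|\le e^{-\gamma N_j/3}$ on the domain of $k_{j+1}$.
\end{lemma}
\begin{proof}
Let
\[
\cU=\{k\in\R^d:\ ||k|-R|\le R^{-1/5},\ \min\nolimits_\pm|k\pm R\xi_0|\le R^{1/3}\}.
\]
On the complex $R^{-1/5}$-neighborhood of $\cU$ we have $|D_0|\le5R^{4/5}$. So by \eqref{eq:direction}, $|D_x|\ge R^{9/10}$ there for $x\in\Lambda_0\setminus\{0\}$. Take $g_x=\delta_x/D_x(k)$. Then (A) holds on this whole neighborhood, and $F_0=D_0+O(R^{-9/10})$ because $v_0=0$. By Cauchy's estimates, the gradient and Hessian of $F_0-D_0$ are $O(R^{-1/2})$ on the neighborhood of half the width. We center $\cB_0$ at the zero of $F_0$ in $\cU\cap\R_+\xi_0$. The radial derivative of $F_0$ is $2R+O(1)$ on $\cB_0$, and the implicit function theorem gives (B).

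For the step, center $\cB_{j+1}$ at $k'=k_j(\phi_{j+1})$ and keep the old $g_x$. Each $x\in\Lambda_{j+1}\setminus\Lambda_j$ is $(\gamma,t_{j+1})$-regular for $k'$. Take $g_x$ from Lemma \ref{lem:dual}, independent of $k$. The equation for $g_x$ gives $\|D(k')g_x\|^*_{x,\gamma}\le Ce^{t_{j+1}}$. By \eqref{eq:rel}, $r_x$ varies on $\cB_{j+1}$ by at most $CEe^{-t_{j+1}}<\frac14$. Since $|x|>N_j\ge t_{j+1}^3$, condition (A) follows.

We have
\[
a_{j+1}-a_j=(1-\cR_{j+1})^{-1}(\cR_{j+1}-\cR_j)a_j,
\]
and $\cR_{j+1}-\cR_j$ only involves the values of $a_j$ outside $\Lambda_j$. Hence $\|a_{j+1}-a_j\|^*_{0,\gamma/2}\le Ce^{-\gamma N_j/2}$. By (A), $\|\cG_{j+1}a\|_1\le\|a\|^*_{0,\gamma/2}$, so also $\|\psi_{j+1}-\psi_j\|_1\le Ce^{-\gamma N_j/2}$. As $|D_0|\le1$ on $\cB_0$, \eqref{eq:close} follows from \eqref{eq:F}. Cauchy's estimates give the first part of (B). Since $|F_{j+1}(k')|\le e^{-\gamma N_j/3}$, the implicit function theorem in the radial variable gives $k_{j+1}$ and the bound on $k_{j+1}-k_j$.
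\end{proof}

\begin{lemma}\label{lem:lower}
Let $k\in\cB_j$ be real, or let $j=0$ and $k\in\cU$. If $|F_j(k)|\ge e^{-\gamma N_j/2}$, then $\mu_{\Lambda_j}(k)\ge e^{-2t_j}\min(1,|F_j(k)|)$.
\end{lemma}
\begin{proof}
By \eqref{eq:F}, $|c_j|\ge|F_j|/3$. For $f$ supported in $\Lambda_j$, \eqref{eq:psi} gives $\langle Tf,\psi_j\rangle=\overline{c_j}f(0)$. So $|f(0)|\le6\|Tf\|_2/|F_j|$. All other sites of $\Lambda_j$ are weakly $(\gamma,t_j)$-regular, and we apply Lemma \ref{lem:max} with $w=0$.
\end{proof}

Differentiating $F_j(k_j(\phi))=0$ along a unit vector $u\perp\xi_0$ gives
\begin{equation}\label{eq:tangent}
\partial_uk_j=Ru+O(R^{-1/3}).
\end{equation}
Small shifts are controlled by the curvature of the surface.

\begin{lemma}\label{lem:small}
Let $h\ne0$ be real. Assume either that $|h|\le\rho_j$, or that $j=0$, $|h|\le2R^{1/4}$, and the segments $[k_0(\phi),k_0(\phi)+h]$, $\phi\in\mathcal J_0$, lie in $\cU$. Then for $0<\eta\le1$,
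\[
\mes\{\phi\in\mathcal J_j:|F_j(k_j(\phi)+h)|\le\eta|h|\}\le\eta.
\]
\end{lemma}
\begin{proof}
On the segments $[k_j,k_j+h]$, the gradient of $F_j$ is $2R\xi_0+O(R^{1/4})$ and its Hessian is $2I+o(1)$. If $|h\cdot\xi_0|\ge|h|/2$, then $|F_j(k_j+h)|\ge R|h|/2$ everywhere. Otherwise let $u$ be the direction of the component of $h$ orthogonal to $\xi_0$. By \eqref{eq:tangent},
\[
\partial_u\big[F_j(k_j+h)\big]=\big(\nabla F_j(k_j+h)-\nabla F_j(k_j)\big)\cdot\partial_uk_j\ge R|h|.
\]
We conclude by Fubini's theorem.
\end{proof}

\begin{prop}\label{prop:shifts}
Let either $i=j=0$ or $i=j+1$. If $j\ge1$, assume (C) at level $j$. Let $(Q,\Theta)$ be a test pair of level $i+1$, and suppose $|h+n\omega|\ge\rho_i$ for all $n\in Q_{t_{i+1}}$. Then
\[
\mes\{\phi\in\mathcal J_j:\mu_Q(k_j(\phi)+h)\le2e^{-\Theta}\}\le e^{-2L_{i+1}}.
\]
\end{prop}
\begin{proof}
First let $j=0$. Then $\Theta=L^2$ with $L=L_{i+1}$. If $|D_y(k_0(0)+h)|\ge2K$ on $Q$, the set is empty by \eqref{eq:rel}. Otherwise choose $y\in Q$ violating this, and put $h'=h+y\omega$, $q=k_0(0)+h'$. Then $|h'|\ge\rho_i$, $|q|=R+O(1/R)$, and
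\[
\mu_Q(k_0+h)=\mu_{Q-y}(k_0+h')\ge\mu_{\Lambda_0}(k_0+h').
\]

Suppose the component of $q$ orthogonal to $\xi_0$ has length at least $R^{1/4}$, and let $u$ be its direction. By \eqref{eq:tangent}, $\partial_u[D_n(k_0+h')]\ge1$ for all $n\in\Lambda_0$. The eigenvalues of $T_{\Lambda_0}(k_0+h')$ increase at least at this rate, so the measure is at most $C\#\Lambda_0\,e^{-L^2}$.

In the remaining cases $k_0(\phi)+h'\in\cU$. By Lemma \ref{lem:lower} it is enough to estimate the set where $|F_0(k_0+h')|\le e^{-L^2/2}$. If $q\cdot\xi_0>0$, then $|h'|\le2R^{1/4}$ and the segments $[k_0,k_0+h']$ stay within $O(R^{-1/2})$ of the sphere $|k|=R$. Lemma \ref{lem:small} bounds the measure by $e^{-L^2/2}/\rho_i$.

If $q\cdot\xi_0<0$, take any unit $u\perp\xi_0$. Differentiating $F_0(k_0)=0$ twice gives $\partial_u^2k_0=-R\xi_0+o(R)$. Since $\nabla F_0(k_0+h')=-2R\xi_0+o(R)$, we get $\partial_u^2[F_0(k_0+h')]=(4+o(1))R^2$. So the measure is at most $Ce^{-L^2/4}$. All three bounds are less than $e^{-2L}$.

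Now let $j\ge1$, so that the test pair has level $j+2$. We apply Lemma \ref{lem:propagate} to $k(z)=k_j(\phi_j+\rho_jz)+h$, which varies by at most $CR\rho_j\le e^{-7t_j}$. It suffices to find one $\phi\in\mathcal J_j$ with
\begin{equation}\label{eq:one}
\mu_Q(k_j(\phi)+h)\ge e^{-L_{j+2}}.
\end{equation}

Suppose $|h+n\omega|\ge\rho_j$ for all $n\in Q_{t_{j+2}}$. Then (C) applies to each shift $h+y\omega$, $y\in Q$. Since $\#Q\,e^{-L_{j+1}}<\mes\mathcal J_j$, there is $\phi$ for which all sites of $Q$ are $(\gamma,t_{j+1})$-regular. Lemma \ref{lem:max} gives \eqref{eq:one}.

Otherwise $h'=h+n\omega$ satisfies $\rho_{j+1}\le|h'|<\rho_j$ for some $n\in Q_{t_{j+2}}$. By Lemma \ref{lem:small} with $\eta=\rho_j^d$, there is $\phi\in\mathcal J_j$ with $|F_j(k_j(\phi)+h')|\ge\rho_j^d\rho_{j+1}$. Since $Q-n\subset\Lambda_j$, Lemma \ref{lem:lower} gives \eqref{eq:one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
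By Lemma \ref{lem:AB}, only (C) remains. At level $0$ it follows from Theorem \ref{thm:B}(b) and Proposition \ref{prop:shifts} with $i=j=0$.

Let $h$ be as in (C) at level $j+1$, and suppose that $k_{j+1}(\phi)+h\in W_{j+2}$ with $\phi\in\mathcal J_{j+1}\subset\mathcal J_j$. Then $\mu_Q(k_{j+1}(\phi)+h)\le e^{-\Theta}$ for a test pair of level $j+2$. This forces $|k_{j+1}(\phi)+h|\le C(R+t_{j+2})$, and near such points $\mu_Q$ has Lipschitz constant $C(R+t_{j+2})$. Since $N_j\ge t_{j+2}^3$, Lemma \ref{lem:AB} gives $\mu_Q(k_j(\phi)+h)\le2e^{-\Theta}$. By Proposition \ref{prop:shifts} with $i=j+1$, these $\phi$ have measure at most $t_{j+2}e^{-2L_{j+2}}\le e^{-L_{j+2}}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We start with (b). Choose a maximal $\rho_0/40$-separated set of directions satisfying \eqref{eq:direction}, and construct a patch of level $0$ for each. In each patch of level $j$, choose a maximal $\rho_{j+1}/20$-separated set of admissible points and construct the corresponding patches of level $j+1$. There are at most $\rho_j^{-2d}$ patches of level $j$.

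Discard the directions violating \eqref{eq:direction}, and the directions of the non-admissible points of all patches. By \eqref{eq:admissible} their total measure is at most
\[
R^{-1/11}+C\sum_j\rho_j^{-2d}e^{-L_{j+1}/2}\le2R^{-1/11}.
\]

For each remaining direction there are $\xi_0$, $\phi$, and an infinite chain of patches with $|\phi-\phi_j|\le\rho_j/20$ for all $j$. The balls $\cB_j$ shrink to the real point $k=\lim k_j(\phi)$, which has the given direction. By (B), $|F_j(k)|\le CRe^{-2t_j}$, so $c_j(k)\to0$. By \eqref{eq:close} and \eqref{eq:psi}, $\psi_j(k)$ converges in $\ell^1$ to a function $\psi$ with
\begin{equation}\label{eq:final}
T(k)\psi=0,\qquad\|\psi-\delta_0\|^*_{0,\gamma/2}\le CR^{-1/2}.
\end{equation}
This proves (b).

For (a), fix $\eta>0$ with $\eta\sum_ne^{-\gamma|n|/2}\le\frac14$, and a large $R_0$. Consider the triples $(k,E,\psi)$ with $k\in\R^d$, $|k|\ge R_0$, $E\in\R$, such that $\psi$ solves $T(k)\psi=0$ at energy $E$ and $\|\psi-\delta_0\|^*_{0,\gamma/2}\le\eta$. The equation at the origin gives $E=|k|^2+O(1)$. So over compact sets of $k$ the triples form a compact subset of $\R^d\times\R\times\ell^1$. Their projection $\Omega\subset\R^d$ is closed, and there is a Borel selection $k\mapsto(\mathcal E(k),\psi_k)$ on $\Omega$.

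For two triples with momenta $r\xi$ and $r'\xi$ on the same ray,
\[
(E-E')\langle\psi,\psi'\rangle=(r-r')\sum_n(r+r'+2\xi\cdot n\omega)\psi(n)\overline{\psi'(n)}.
\]
Hence $E-E'=(r-r')(r+r'+O(1))$. Thus $\mathcal E(k)$ is uniquely determined and is locally bi-Lipschitz on the intersection of $\Omega$ with each ray. By \eqref{eq:final}, each $E\ge E_0$ is attained on a set of rays of positive measure. Fubini's theorem now shows that the preimage under $\mathcal E$ of a null set is null, and that the preimage of a subset of $[E_0,\infty)$ of positive measure has positive measure. Multiplication by $\mathcal E$ on $L^2(\Omega)$ is therefore absolutely continuous, and its spectrum contains $[E_0,\infty)$.

Define
\[
(Uf)(x)=(2\pi)^{-d/2}\sum_n\int_\Omega f(k)\psi_k(n)e^{i(k+n\omega)\cdot x}\,dk.
\]
By Plancherel's theorem applied to each term, $U$ differs from the inverse Fourier transform by an operator of norm at most $\frac14$. So $U:L^2(\Omega)\to L^2(\R^d)$ is bounded and bounded below. For compactly supported $f$ we have $Uf\in H^2(\R^d)$ and $HUf=U(\mathcal Ef)$. It follows that $U$ intertwines the resolvents of $\mathcal E$ and $H$. The isometry in the polar decomposition of $U$ then identifies multiplication by $\mathcal E$ with the restriction of $H$ to a reducing subspace. This proves (a).
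\end{proof}

\section{Examples}\label{sec:examples}

We justify Remark \ref{rem:A}(a). For independent $n_1,\dots,n_d$, the determinant in \eqref{eq:D} is a non-zero polynomial in $\omega$ of degree $d$ with integer coefficients. The Borel--Cantelli lemma shows that almost every $\omega$ is Diophantine and has every $\tau>(b-d)/d$ as an exponent.

Now let the coordinates of the $\omega_i$ be real algebraic numbers. We say that $\omega$ is in \emph{general position} if none of the determinants in \eqref{eq:D} vanishes. Liouville's inequality then gives \eqref{eq:D}. The map $z\mapsto z\omega$ has rank $\min(m,d)\ge md/b$ on every rational subspace of dimension $m$. By Schmidt's criterion for Roth systems \cite[Ch.~VI]{Sch80}, this rank condition implies that every $\tau>(b-d)/d$ is an exponent. Finally, $19/3<3+2\sqrt3$ and $3/4<\sqrt3/2$.

By the Cauchy--Binet formula, $\omega$ is in general position whenever its $d\times d$ minors are linearly independent over $\mathbb Q$. For instance, for every real $\lambda$ the absolutely continuous spectrum of
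\[
-\Delta+\lambda\big(\cos x_1+\cos x_2+\cos x_3+\cos(\sqrt2\,x_1+\sqrt3\,x_2+\sqrt5\,x_3)\big)
\]
on $L^2(\R^3)$ contains a half-line.

\end{document}
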